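\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\, \mathrm{d}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}

\title[Free boundaries in nonlocal Bernoulli problems]{Sharp regularity and free boundary geometry for nonlocal Bernoulli problems with variable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bernoulli problem in $\R^d$ for a symmetric nonlocal operator of order $2s\in(0,2)$ with a measurable kernel $K(x,y)$. We find the sharp H\"older exponent of one- and two-phase minimizers. Next, we characterize the sets that occur locally as one-phase free boundaries. In particular, their Hausdorff dimensions fill exactly the interval $[d-1,d-s)$. Finally, if the kernel is H\"older continuous under simultaneous translations of $x$ and $y$, we prove that the free boundary is $(d-1)$-Ahlfors regular and rectifiable, and has a tangent plane outside a set of dimension less than $d-1$. This last result uses no extension or monotonicity formula, and it covers every translation-invariant kernel in the ellipticity class, without smoothness or homogeneity.
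\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq1$ and $s\in(0,1)$, and write $k(x,y)=|x-y|^{-d-2s}$. Throughout this article, a \emph{kernel} is a measurable function $K$ such that
\begin{equation}\label{e:kernel}
K(x,y)=K(y,x),\qquad \lambda k(x,y)\leq K(x,y)\leq \Lambda k(x,y),\qquad x,y\in\R^d,
\end{equation}
for some $0<\lambda\leq\Lambda$. Given a bounded open set $\Omega\subset\R^d$, the nonlocal Bernoulli functional is
\begin{equation}\label{e:JK}
\mathcal J_K(u)=\iint_{\R^{2d}\setminus(\Omega^c)^2}K(x,y)|u(x)-u(y)|^2\dd y\dd x+|\{u>0\}\cap\Omega|.
\end{equation}
We say that $u$ has \emph{finite energy in $\Omega$} if $\mathcal J_K(u)<\infty$. Such a function is a \emph{minimizer in $\Omega$} if $\mathcal J_K(u)\leq\mathcal J_K(v)$ whenever $v=u$ outside $\Omega$. A \emph{one-phase} minimizer is one that is nonnegative in $\R^d$; in the \emph{two-phase} problem there is no sign condition. The associated operator is
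\[
\mathcal L_Ku(x)=\mathrm{p.v.}\int_{\R^d}K(x,y)[u(y)-u(x)]\dd y,
\]
and we call weak solutions of $\mathcal L_Kv=0$ with finite energy \emph{harmonic}.

Snelson and Teixeira \cite{ST} introduced the problem in this generality. They proved that minimizers are H\"older continuous, and that one-phase minimizers grow like the $s$-th power of the distance to the free boundary. They left open the structure of the free boundary, both for measurable kernels and for kernels with some regularity. We sharpen their estimates and address both cases. It turns out that measurable kernels allow fractal free boundaries, which can be described completely, while any amount of H\"older continuity rules them out.

\subsection{Main results}

A constant is \emph{universal} if it depends only on $d$, $s$, $\lambda$, and $\Lambda$. We combine the local average and the tail of a function in the quantity
\[
T(f;x,r)=r^{2s}\int_{\R^d}\frac{|f(y)|}{(r+|y-x|)^{d+2s}}\dd y.
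\]
By \cite[Theorem 1.2]{DKP16}, there are universal $\beta\in(0,1]$ and $C_\beta$ such that every function $v$ harmonic in a ball $B_r(x)$ satisfies
\begin{equation}\label{e:beta}
\osc_{B_\rho(x)}v\leq C_\beta\Big(\frac\rho r\Big)^\beta\bigg[\Big(\fint_{B_r(x)}v^2\Big)^{1/2}+T(v;x,r)\bigg],\qquad 0<\rho\leq r/2.
\end{equation}
A particular kernel may admit a better exponent. Our first result says that minimizers inherit this exponent, up to the threshold $s$.

\begin{theorem}\label{t:holder}
Suppose that \eqref{e:beta} holds for the kernel $K$ with some $\beta\in(0,1]$, $\beta\neq s$, and let $\alpha=\min\{\beta,s\}$. If $u$ is a one- or two-phase minimizer and $B_r(x_0)\subset\Omega$, then
\[
r^\alpha[u]_{C^\alpha(B_{r/2}(x_0))}\leq C\bigg[\Big(\fint_{B_r(x_0)}u^2\Big)^{1/2}+T(u;x_0,r)+r^s\bigg],
\]
where $C$ depends only on $d$, $s$, $\lambda$, $\Lambda$, $\beta$, and $C_\beta$.
\end{theorem}

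The exponent obtained in \cite{ST} is $\beta/(6+d/s)$. (The summand $r^s$, which is not displayed there, comes from the volume term.) No exponent above $s$ is possible, by the next theorem. Nor can minimizers be more regular than harmonic functions: by the Poincar\'e inequality, a bounded harmonic function becomes a minimizer when a large constant is added to it.

The remaining results concern one-phase minimizers. We use the continuous representative of $u$ and write
\[
P=\{u>0\}\cap\Omega,\qquad Z=\Omega\setminus P,\qquad \Gamma=\partial P\cap\Omega,\qquad \delta(x)=\dist(x,\Gamma).
\]

\begin{theorem}\label{t:geometry}
There are universal $c,C,\eps>0$ such that, for every one-phase minimizer, every $z\in\Gamma$, and every $r>0$ with $B_{4r}(z)\subset\Omega$:
\begin{enumerate}
\item[(i)] $c\,\delta^s\leq u\leq C\delta^s$ in $P\cap B_r(z)$;
\item[(ii)] each of $P\cap B_r(z)$ and $Z\cap B_r(z)$ contains a ball of radius $cr$;
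\item[(iii)] $|\{\delta<t\}\cap B_r(z)|\leq C(t/r)^{s+\eps}r^d$ for $0<t\leq r$.
\end{enumerate}
\end{theorem}

In contrast to \cite[Theorem 1.2]{ST}, the upper bound in (i) involves no norm of $u$. In \cite{ST}, uniform density of $P$ and a bound $\dim_{\mathcal H}\Gamma<d$ are obtained only when minimizers are of class $C^s$. Here they hold for every kernel, and (iii) gives $\dim_{\mathcal H}\Gamma\leq d-s-\eps$.

Our third result is the converse: locally, (ii) and (iii) are the only restrictions on a free boundary.

\begin{theorem}\label{t:converse}
Let $U,\Omega\subset\R^d$ be nonempty bounded open sets. Suppose that, for some $c,C,\eps,r_0>0$, properties \textup{(ii)} and \textup{(iii)} hold with $U$, $\R^d\setminus U$, $\dist(\cdot,\partial U)$ in place of $P$, $Z$, $\delta$, for all $r<r_0$ and all $z\in\partial U$ with $\dist(z,\Omega)<r_0$. Then there are a kernel $K$, satisfying \eqref{e:kernel} with $\lambda=1$ and some $\Lambda$, and bounded, compactly supported, nonnegative exterior data, for which $\mathcal J_K$ has a unique minimizer $u$, and
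\[
\{u>0\}\cap\Omega=U\cap\Omega.
\]
\end{theorem}

For example, the von Koch snowflake is a free boundary when $d=2$ and $s<2-\log4/\log3$. Combining the last two theorems, we obtain:

\begin{corollary}\label{c:dimension}
Fix $d$ and $s$. The Hausdorff dimensions of nonempty free boundaries of one-phase minimizers, over all kernels and all $\lambda,\Lambda$, are exactly the numbers in $[d-1,d-s)$.
\end{corollary}

Next, we consider kernels such that, for some $\sigma\in(0,1]$,
\begin{equation}\label{e:diagonal}
|K(x+h,y+h)-K(x,y)|\leq\Lambda|h|^\sigma k(x,y),\qquad x,y,h\in\R^d.
\end{equation}
This holds, after enlarging $\Lambda$, if $K/k$ is H\"older continuous. It also holds for every measurable translation-invariant kernel, since it requires no regularity in $x-y$.

\begin{theorem}\label{t:perimeter}
Assume \eqref{e:diagonal}. There are $c,C,\gamma>0$, depending only on $d$, $s$, $\lambda$, $\Lambda$, and $\sigma$, such that every one-phase minimizer has the following properties.
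\begin{enumerate}
\item[(a)] If $z\in\Gamma$, $B_{4r}(z)\subset\Omega$, and $0<t\leq r\leq1$, then
\[
|\{\delta<t\}\cap B_r(z)|\leq Ctr^{d-1},\qquad cr^{d-1}\leq\mathcal H^{d-1}(\Gamma\cap B_r(z))\leq Cr^{d-1}.
\]
The set $P$ has locally finite perimeter in $\Omega$, and $\Gamma$ is $(d-1)$-rectifiable.
\item[(b)] There is a set $\Sigma\subset\Gamma$ with $\dim_{\mathcal H}\Sigma\leq d-1-\gamma$ (meaning $\Sigma=\emptyset$ if $d=1$) such that every $z\in\Gamma\setminus\Sigma$ has a neighborhood in which
\[
\{(x-z)\cdot\nu>C_z|x-z|^{1+\gamma}\}\subset P\subset\{(x-z)\cdot\nu\geq-C_z|x-z|^{1+\gamma}\}
\]
for some unit vector $\nu=\nu(z)$ and some constant $C_z$.
\end{enumerate}
\end{theorem}

We do not claim that $\Sigma$ is closed or that $\gamma$ is optimal. For stable operators, the flatness theorem of Ros-Oton and Weidner \cite{RW2} turns (b) into partial regularity in the usual sense:

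\begin{corollary}\label{c:stable}
Let $K(x,y)=a\big(\frac{x-y}{|x-y|}\big)k(x,y)$ be a kernel with $a\in C^\mu(\mathbb S^{d-1})$ for some $\mu>\max\{0,1-2s\}$. Then the free boundary of a one-phase minimizer is $C^{1,\alpha}$, for every $\alpha<s/2$, outside a relatively closed set of Hausdorff dimension at most $d-1-\gamma$.
\end{corollary}

\subsection{Proof ideas}

Theorem \ref{t:holder} comes from a classical perturbation argument, in which $u$ is written as a sum of differences of harmonic replacements. Each difference has compact support, so no tails accumulate.

The number $d-s$ has a simple origin. The measure $\mathcal L_Ku$ is locally finite, and on $Z$ its density is at least $c\,\delta^{-s}$. Hence $\delta^{-s}$ is integrable there, at every scale, and this leads to Theorem \ref{t:geometry}(iii). For the converse, we start from a function comparable to $\delta^s$ in $U$ and design a kernel that makes it harmonic. The kernel carries a flow from large Whitney cubes to small ones, and the integrability of $\delta^{-s}$ is what keeps it elliptic. We then increase the kernel on pairs of points of the zero set. This leaves the equation unchanged, but makes it expensive to enlarge the positivity set.

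For Theorem \ref{t:perimeter}, let $D_h$ be the set of $x$ such that $x$ and $x+h$ lie in different phases. Finite perimeter means that $|D_h|\leq C|h|$ locally. The difference between $2|D_h|$ and $|D_{2h}|$ comes from triples $x$, $x+h$, $x+2h$ along which the phases alternate. At such a triple, $w=u(\cdot+h)-u$ changes sign, and this contributes to the interaction $\iint k(x,y)w_+(x)w_-(y)$. By exchanging parts of $u$ and $u(\cdot+h)$, we show that if the $|h|$-neighborhood of $\Gamma$ has volume $O(|h|^\kappa)$, then the alternating triples have volume $O(|h|^{\kappa+\theta})$, with $\theta>0$ independent of $\kappa$. This improves $\kappa$ by a fixed amount. We start from $\kappa=s$ and reach $\kappa=1$ in finitely many steps.

\subsection{Related work}

The variational theory of the Bernoulli problem goes back to Alt and Caffarelli \cite{AC}. For the fractional Laplacian, optimal regularity and nondegeneracy are due to Caffarelli, Roquejoffre, and Sire \cite{CRS}, and flat free boundaries were treated in \cite{DR,DSS}. Finiteness of the perimeter and smallness of the singular set were proved by De Silva and Savin \cite{DS} for $s=1/2$, and by Engelstein, Kauranen, Prats, Sakellaris, and Sire \cite{EKPSS} for all $s$. These works use the extension and a monotonicity formula. For that operator, their bound on the singular set is stronger than ours.

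For translation-invariant kernels, Ros-Oton and Weidner \cite{RW1} proved universal $C^s$ bounds, nondegeneracy, and density estimates in the one-phase problem. Thus Theorem \ref{t:geometry}(i) and the measure version of (ii) were known in that case. For the kernels of Corollary \ref{c:stable}, they showed in \cite{RW2} that the regular set is open and dense, and that it is the whole free boundary if $d=2$ and $a\in C^2$. Higher regularity is studied in \cite{BRW}. More recently, Costa and Marcon \cite{CM} obtained H\"older and growth estimates in the spirit of \cite{ST} for the fractional $p$-Laplacian. For linear boundary regularity with H\"older coefficients, see \cite{KW}. We know of no earlier estimate of the perimeter, or of the dimension of the singular set, for general kernels in arbitrary dimension, and of no earlier version of Theorem \ref{t:converse}.

Several of our tools are borrowed. The interaction between a minimizer and its translate was exploited for nonlocal minimal surfaces by Savin and Valdinoci \cite{SV} and by Cinti, Serra, and Valdinoci \cite{CSV}, who deduced $BV$ estimates from it. It also drives the planar result of \cite{RW2}. Those arguments use domain variations and derivatives of the kernel, which the exchange argument and the iteration on $\kappa$ allow us to avoid. Choosing coefficients to fit a prescribed solution outside a fractal is in the spirit of David and Mayboroda \cite{DM}. Other sources are indicated where they are used.

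\subsection{Organization of the paper}

Section \ref{s:pre} collects basic facts, and Section \ref{s:holder} contains the proof of Theorem \ref{t:holder}. Theorem \ref{t:geometry} is proved in Section \ref{s:geometry} and its converse in Section \ref{s:converse}. The two parts of Theorem \ref{t:perimeter} occupy Sections \ref{s:perimeter} and \ref{s:flat}. The proofs do not rely on the results of \cite{ST}.

\section{Preliminary results}\label{s:pre}

We write
\[
\E(f,g)=\iint_{\R^{2d}}K(x,y)(f(x)-f(y))(g(x)-g(y)),\qquad [f]_A^2=\iint_{A\times A}k(x,y)|f(x)-f(y)|^2,
\]
and $[f]=[f]_{\R^d}$. The space $H_0^s(A)$ consists of the functions in $H^s(\R^d)$ that vanish a.e.\ outside $A$. We fix $q=q(d,s)>2$ for which the Sobolev inequality $\|\phi\|_{L^q}\leq C[\phi]$ holds on $H^s_0(B_1)$.

\subsection{Basic properties of minimizers}

A function of finite energy is square integrable against $(1+|y|)^{-d-2s}$, so $T$ is finite for it. It is a minimizer exactly when
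\begin{equation}\label{e:min}
2\E(u,\phi)+\E(\phi,\phi)+|\{u+\phi>0\}\cap\Omega|-|\{u>0\}\cap\Omega|\geq0\quad\text{for all }\phi\in H^s_0(\Omega).
\end{equation}
Minimality passes to open subsets. Moreover,
\[
u_{z,r}(x)=r^{-s}u(z+rx)
\]
is a minimizer in $(\Omega-z)/r$ for the kernel $r^{d+2s}K(z+rx,z+ry)$. This rescaling preserves \eqref{e:kernel}, and it preserves \eqref{e:diagonal} if $r\leq1$.

The \emph{harmonic replacement} of $u$ in a ball $B\subset\Omega$ is the function $v\in u+H^s_0(B)$ with $\E(v,\phi)=0$ for all $\phi\in H^s_0(B)$. The next lemma is standard; compare \cite{ST,RW1}.

\begin{lemma}\label{l:replacement}
A minimizer $u$ satisfies $\E(u,\phi)\leq0$ for all nonnegative $\phi\in H^s_0(\Omega)$. Its harmonic replacement $v$ in a ball $B\subset\Omega$ of radius $r$ satisfies
\[
v\geq u,\qquad \E(v-u,v-u)\leq|\{u\leq0\}\cap B|,\qquad \fint_B|v-u|^2\leq Cr^{2s}.
\]
In particular, $u$ is harmonic in $B$ if $u>0$ a.e.\ in $B$.
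\end{lemma}

\begin{proof}
For the first claim, use $-t\phi$ in \eqref{e:min} and let $t\downarrow0$. It gives $\E((u-v)_+,(u-v)_+)\leq\E(u-v,(u-v)_+)\leq0$, so $v\geq u$. For $\phi=v-u$ we have $\E(u,\phi)=-\E(\phi,\phi)$, so \eqref{e:min} gives the energy bound. The $L^2$ bound follows by the Poincar\'e inequality.
\end{proof}

If $u$ is a one-phase minimizer and $\zeta$ is Lipschitz with compact support in $\Omega$, then $\E(u,\zeta^2u)\leq0$. Expanding the square gives
\begin{equation}\label{e:cacc}
\E(\zeta u,\zeta u)\leq\E(\zeta u,\zeta u)-\E(u,\zeta^2u)=\iint K(x,y)u(x)u(y)|\zeta(x)-\zeta(y)|^2.
\end{equation}
If $\zeta$ vanishes outside $B_\rho$ and $\rho'>\rho$, then for any $f$,
\begin{equation}\label{e:cutoff}
\iint k(x,y)|f(x)f(y)||\zeta(x)-\zeta(y)|^2\leq C_{\rho,\rho'}\Lip(\zeta)^2\Big(\|f\|^2_{L^2(B_{\rho'})}+T(f;0,1)^2\Big).
\end{equation}
Indeed, on $B_{\rho'}\times B_{\rho'}$ we use $2|f(x)f(y)|\leq f(x)^2+f(y)^2$, and for $x\in B_\rho$, $y\notin B_{\rho'}$ we use $k(x,y)\leq C(1+|y|)^{-d-2s}$.

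\subsection{Estimates for the linear equation}

Besides \eqref{e:beta}, we need the Harnack inequality, including the control of the tail that comes with it. See \cite{Cozzi} for both estimates in the finite energy class used here.

\begin{proposition}[{\cite[Theorem 1.1 and Lemma 4.2]{DKP14}}]\label{p:harnack}
If $v$ is harmonic and nonnegative in $B_r(x)$, then, with $C$ universal,
\[
\sup_{B_{r/2}(x)}v+T(v_+;x,r)\leq C\Big(\inf_{B_{r/2}(x)}v+T(v_-;x,r)\Big).
\]
\end{proposition}

\section{The sharp H\"older exponent in the two-phase problem}\label{s:holder}

\begin{proof}[Proof of Theorem \ref{t:holder}]
By scaling, take $x_0=0$ and $r=1$, and let $N\geq1$ be the bracket on the right side of the estimate. Fix $x\in B_{1/2}$. For $j\geq1$, let $r_j=2^{-j}$ and let $v_j$ be the harmonic replacement of $u$ in $B_{r_j}(x)$. The difference $g_j=v_{j+1}-v_j$ is harmonic in $B_{r_{j+1}}(x)$ and vanishes outside $B_{r_j}(x)$. By Lemma \ref{l:replacement},
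\[
\Big(\fint_{B_{r_{j+1}}(x)}g_j^2\Big)^{1/2}+T(g_j;x,r_{j+1})\leq Cr_j^s.
\]
The corresponding quantity for $v_1$ on $B_{1/2}(x)$ is at most $CN$. Applying \eqref{e:beta} to each term of $v_n=v_1+\sum_{j<n}g_j$, we find
\[
\osc_{B_{r_{n+1}}(x)}v_n\leq CNr_n^\beta+Cr_n^\beta\sum_{j<n}r_j^{s-\beta}\leq CNr_n^\alpha,
\]
since $\beta\neq s$. Lemma \ref{l:replacement} then gives
\[
\fint_{B_{r_{n+1}}(x)}|u-v_n(x)|^2\leq CN^2r_n^{2\alpha}\qquad\text{for all }x\in B_{1/2},\ n\geq1.
\]
Together with $\|u\|_{L^2(B_1)}\leq CN$, this proves the theorem by Campanato's criterion.
\end{proof}

In particular, all minimizers are continuous in $\Omega$, since the universal exponent in \eqref{e:beta} may be taken smaller than $s$.

\section{Growth, nondegeneracy, and the size of the free boundary}\label{s:geometry}

In this section $u$ is a one-phase minimizer and all constants are universal. We begin with a De Giorgi iteration that will give both the upper growth bound and the density of $Z$.

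\begin{lemma}\label{l:upper}
Let $p=2q/(q-2)$. If $u(z)=0$ and $B_r(z)\subset\Omega$, then
\begin{equation}\label{e:density}
\big(r^{-s}T(u;z,r)\big)^p\leq Cr^{-d}|Z\cap B_r(z)|.
\end{equation}
Moreover, $T(u;z,r)+\sup_{B_{r/2}(z)}u\leq Cr^s$.
\end{lemma}

\begin{proof}
Take $z=0$ and $r=1$, and assume $T:=T(u;0,1)>0$. For $j\geq0$, let $r_j=\frac12+2^{-j-1}$, let $a_j=|Z\cap B_{r_j}|$, and let $v_j\geq u$ be the harmonic replacement in $B_{r_j}$. For $x\in B_{r_{j+1}}$, Proposition \ref{p:harnack} gives
\[
v_j(x)\geq c\,T(u;x,2^{-j-2})\geq c\,4^{-j}T.
\]
By the Sobolev inequality and Lemma \ref{l:replacement},
\[
(c\,4^{-j}T)^qa_{j+1}\leq\|v_j-u\|_{L^q}^q\leq Ca_j^{q/2}.
\]
Thus $b_j=T^{-p}a_j$ satisfies $b_{j+1}\leq C4^{qj}b_j^{q/2}$. If $b_0$ were below a universal constant, then $b_j\to0$ and $|Z\cap B_{1/2}|=0$. In that case $u$ would be harmonic in $B_{1/2}$, and Proposition \ref{p:harnack} would give $u(0)>0$. This proves \eqref{e:density}, and hence $T\leq C$. Finally,
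\[
\sup_{B_{1/2}}u\leq\sup_{B_{1/2}}v_0\leq C\fint_{B_{1/2}}v_0\leq C(T+1)\leq C.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:energy}
If $z\in\Gamma$ and $B_{3r}(z)\subset\Omega$, then $[u]^2_{B_r(z)}\leq Cr^d$, and
\[
\iint k(x,y)|u(x)-u(y)||\phi(x)-\phi(y)|\leq Cr^{d/2}[\phi]\qquad\text{for all }\phi\in H^s_0(B_r(z)).
\]
\end{lemma}

\begin{proof}
Take $z=0$ and $r=1$. Lemma \ref{l:upper} bounds $\sup_{B_{3/2}}u$ and $T(u;0,1)$, so \eqref{e:cacc} and \eqref{e:cutoff} give $[u]_{B_{5/4}}\leq C$. The integral over $B_{5/4}\times B_{5/4}$ is therefore at most $C[\phi]$. The rest is at most $C\|\phi\|_{L^1}(\sup_{B_1}u+T(u;0,1))\leq C[\phi]$.
\end{proof}

\begin{lemma}\label{l:lower}
If $B_r(x)\subset P$, then $u(x)\geq cr^s$.
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$. Let $\zeta$ be a cutoff supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. Since $u$ is harmonic in $B_1$, we have $\E(u,\zeta u)=0$. Using \eqref{e:min} with $\phi=-\zeta u$, and then \eqref{e:cacc}, \eqref{e:cutoff}, and Proposition \ref{p:harnack}, we obtain $|B_{1/8}|\leq\E(\zeta u,\zeta u)\leq Cu(0)^2$.
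\end{proof}

These lemmas already give Theorem \ref{t:geometry}(i). Indeed, let $x\in P\cap B_r(z)$ with $z\in\Gamma$ and $B_{4r}(z)\subset\Omega$. Then $B_{\delta(x)}(x)\subset P$, which gives the lower bound. There is a nearest point $z'\in\Gamma$ to $x$, and $B_{2\delta(x)}(z')\subset\Omega$, which gives the upper bound.

To find a large ball in $P$, we adapt Caffarelli's argument of points with geometrically increasing values; see \cite{CS,CRS}. The tail term in the Harnack inequality takes the place of interior regularity.

\begin{lemma}\label{l:ball}
If $z\in\Gamma$ and $B_{4r}(z)\subset\Omega$, then $P\cap B_r(z)$ contains a ball of radius $cr$.
\end{lemma}

\begin{proof}
We first find universal $N\geq8$ and $\eta>0$ such that
\begin{equation}\label{e:increase}
\sup_{B_{N\delta(x)}(x)}u>(1+\eta)u(x)\qquad\text{if }x\in P\text{ and }B_{N\delta(x)}(x)\subset\Omega.
\end{equation}
Rescale so that $\delta(x)=1$, and let $z'\in\Gamma$ satisfy $|x-z'|=1$. Then $c\leq u(x)\leq C$. If \eqref{e:increase} fails, $f=(1+\eta)u(x)-u$ is harmonic in $B_1(x)$ and nonnegative in $B_N(x)$. Since $f_-\leq u$, Lemma \ref{l:upper} gives
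\[
T(f_-;x,1)\leq CN^{-2s}T(u;z',N/2)\leq CN^{-s}.
\]
The same lemma gives $u\leq u(x)/2$ on a ball of universal radius about $z'$, so $T(f_+;x,1)\geq c$. Proposition \ref{p:harnack} now yields $c\leq C(\eta+N^{-s})$, which is false for small $\eta$ and large $N$.

Choose $x_1\in P\cap B_{r/8}(z)$, and let $x$ maximize
\[
\Phi(y)=u(y)^{1/s}-\eps_1|y-x_1|
\]
over $\overline B_{r/2}(z)$, with $\eps_1>0$ to be fixed. As $\Phi(x)\geq\Phi(x_1)>0$, we have $x\in P$ and $|x-x_1|\leq C\delta(x)/\eps_1$. Suppose that $(N+C/\eps_1)\delta(x)\leq r/4$. Then $B_{N\delta(x)}(x)\subset B_{r/2}(z)$, and \eqref{e:increase} gives a point $y$ of this ball with
\[
\Phi(y)-\Phi(x)\geq\eta u(x)^{1/s}-\eps_1N\delta(x)\geq(c\eta-\eps_1N)\delta(x).
\]
For $\eps_1=c\eta/(2N)$, this contradicts maximality. Hence $\delta(x)\geq cr$, and $B_{\delta(x)}(x)$ is the required ball.
\end{proof}

It follows that $\Gamma$ has no density points, so $|\Gamma|=0$. Also, $T(u;z,r)\geq cr^s$ by Lemma \ref{l:lower}, and \eqref{e:density} gives
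\begin{equation}\label{e:Zdensity}
|Z\cap B_r(z)|\geq cr^d\qquad\text{if }z\in\Gamma\text{ and }B_{4r}(z)\subset\Omega.
\end{equation}
The next estimate is the source of the codimension $s$.

\begin{lemma}\label{l:aikawa}
If $z\in\Gamma$ and $B_{4r}(z)\subset\Omega$, then $\int_{Z\cap B_r(z)}\delta^{-s}\dd x\leq Cr^{d-s}$.
\end{lemma}

\begin{proof}
Take $z=0$ and $r=1$. For $x\in B_1\setminus\overline P$, apply Lemma \ref{l:ball} with radius $\delta(x)/2$ at a nearest free boundary point. With Lemma \ref{l:lower}, this gives
\[
\int K(x,y)u(y)\dd y\geq c\,\delta(x)^{-s}.
\]
Fix a nonnegative $\zeta\in C_c^\infty(B_{4/3})$ equal to $1$ on $B_1$, and let $\phi\in C_c^\infty(B_1\setminus\overline P)$ with $0\leq\phi\leq1$. Since $u\phi=0$ and $\E(u,\zeta-\phi)\leq0$,
\[
c\int\phi\,\delta^{-s}\leq2\iint K(x,y)\phi(x)u(y)=-\E(u,\phi)\leq-\E(u,\zeta)\leq C,
\]
by Lemma \ref{l:energy}. Let $\phi$ increase to the indicator of $B_1\setminus\overline P$, and recall that $|\Gamma|=0$.
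\end{proof}

Integral conditions of this kind are known to improve themselves; compare \cite{LT}. The proof below includes the short argument we need.

\begin{proof}[Proof of Theorem \ref{t:geometry}]
We have proved (i) and half of (ii). By Lemma \ref{l:aikawa},
\[
|Z\cap B_{r/2}(z)\cap\{\delta<\eta r\}|\leq C\eta^sr^d.
\]
For a small universal $\eta$, \eqref{e:Zdensity} therefore provides $y\in Z\cap B_{r/2}(z)$ with $\delta(y)\geq\eta r$. This proves (ii). Let $c_0\in(0,1)$ be its constant.

For (iii), we may assume $t\leq r/6$. Let $E=\Gamma\cap B_{2r}(z)$, let $E_t$ be its open $t$-neighborhood, and let $\mu=\delta^{-s}\one_Z\dd x$. Choose a maximal $2t$-separated set $\{z_i\}\subset E$, and let $n(t)$ be its cardinality. The balls $B_{3t}(z_i)$ cover $E_t$. The balls $B_t(z_i)\subset E_t$ are disjoint, and by (ii) each contains a ball of radius $c_0t/2$ in $Z$ on which $c_0t/2\leq\delta\leq t$. With Lemma \ref{l:aikawa}, we get
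\[
c\,n(t)t^{d-s}\leq\mu(E_t\setminus E_{c_0t/2})\leq\mu(E_t)\leq Cn(t)t^{d-s}.
\]
Hence $\mu(E_{c_0t/2})\leq(1-c)\mu(E_t)$. Since $n(r/6)\leq C$, iteration gives $\mu(E_t)\leq C(t/r)^\eps r^{d-s}$ with $\eps>0$ universal. Therefore
\[
|\{\delta<t\}\cap B_r(z)|\leq|E_t|\leq Cn(t)t^d\leq Ct^s\mu(E_t)\leq C(t/r)^{s+\eps}r^d.\qedhere
\]
\end{proof}

\section{Minimizers with a prescribed free boundary}\label{s:converse}

Let $U$ and $\Omega$ be as in Theorem \ref{t:converse}. In this section $\delta=\dist(\cdot,\partial U)$, and constants may depend on all the data of that theorem. Property (iii) implies $|\partial U\cap\Omega|=0$ and
\begin{equation}\label{e:integrable}
\int_{B_r(z)}\delta^{-s}\dd x\leq Cr^{d-s}\qquad\text{if }z\in\partial U,\ \dist(z,\Omega)<r_0,\ r<r_0.
\end{equation}

We use two standard objects from \cite[Chapter VI]{Stein}. The first is the Whitney decomposition of $\R^d\setminus\partial U$ into disjoint half-open cubes $Q$, whose diameters $\ell_Q$ satisfy $\ell_Q\leq\delta\leq5\ell_Q$ on $Q$. The second is a regularized distance $\varrho$, smooth off $\partial U$, with $c\delta\leq\varrho\leq C\delta$ and $|D^j\varrho|\leq C\delta^{1-j}$ for $j=1,2$. Let $\W$ be the family of Whitney cubes that meet $\Omega$. Write $\W=\W_+\cup\W_0$, according to whether a cube lies in $U$ or in $\R^d\setminus\overline U$.

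We assign a \emph{parent} $\widehat Q$ to each $Q\in\W$. Fix $L\geq2$ so large that $\inf_{Q'}\varrho^s\geq2\sup_Q\varrho^s$ for any Whitney cubes with $\ell_{Q'}\geq L\ell_Q$. If $\ell_Q$ is below a small constant $\ell_0$, take a point of $\partial U$ nearest to a point of $Q\cap\Omega$, and apply (ii) there with radius $5L\ell_Q/c$. Let $\widehat Q$ be the Whitney cube containing the center of the resulting ball on the same side of $\partial U$ as $Q$. Then $L\ell_Q\leq\ell_{\widehat Q}\leq C\ell_Q$.

Only finitely many cubes of $\W$ remain. Choose a ball that contains $U$, the cubes of $\W$, the parents chosen so far, and all balls $B_{2\delta(x)+1}(x)$ with $x\in\Omega$. Fix two disjoint unit cubes $S_+$ and $S_0$ outside this ball. The remaining cubes of $\W_+$ receive the parent $S_+$, and those of $\W_0$ receive $S_0$. In all cases,
\begin{equation}\label{e:parent}
c\,\ell_Q\leq\ell_{\widehat Q}\leq\diam(Q\cup\widehat Q)\leq C\ell_Q.
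\end{equation}
In particular, each cube is the parent of a bounded number of cubes.

Starting from $R\in\W$, take successive parents until the chain leaves $\W$. This takes finitely many steps, since diameters at least double within $\W$. Write $R\preceq Q$ if $Q\in\W$ belongs to this chain, allowing $Q=R$, and define
\[
m(Q)=\sum_{R\preceq Q}|R|\ell_R^{-s}.
\]

\begin{lemma}\label{l:flow}
For every $Q\in\W$, we have $m(Q)\leq C\ell_Q^{d-s}$ and
\[
m(Q)-\sum_{R\in\W:\ \widehat R=Q}m(R)=|Q|\ell_Q^{-s}.
\]
\end{lemma}

\begin{proof}
Let $z\in\partial U$ be nearest to a point of $Q\cap\Omega$. Summing \eqref{e:parent} along a chain shows that all $R\preceq Q$ lie in $B_{C\ell_Q}(z)$. They are disjoint, so \eqref{e:integrable} gives the bound when $\ell_Q$ is small. For the finitely many other cubes, it suffices that $\sum_{R\in\W}|R|\ell_R^{-s}<\infty$, which follows from \eqref{e:integrable} by a finite covering. The identity is immediate from the definition.
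\end{proof}

Define
\[
v=\varrho^s\one_U+2\big(\sup\nolimits_U\varrho^s\big)\one_{S_+},\qquad Z_0=\{v=0\}=\R^d\setminus(U\cup S_+).
\]
The cubes of $\W_0$ and their parents lie in $Z_0$. Using (ii) when $\delta(x)$ is small, and the cube $S_0$ otherwise, we see that
\begin{equation}\label{e:killing}
\int_{Z_0}k(x,y)\dd y\geq c\,\delta(x)^{-2s},\qquad x\in U\cap\Omega.
\end{equation}
We use the numbers $m(Q)$ twice. First, they make $v$ harmonic in $U\cap\Omega$.

\begin{lemma}\label{l:kernel}
The function $v$ has finite energy in $\Omega$. There are a kernel $K_*\geq k$ and a constant $C$ such that, for every $\Theta\geq0$, the form $\E$ of the kernel $K=K_*+\Theta k\one_{Z_0\times Z_0}$ satisfies
\[
|\E(v,\phi)|\leq C\int_{Z_0\cap\Omega}|\phi|\,\delta^{-s}\dd x\qquad\text{for all bounded }\phi\in H^s_0(\Omega).
\]
\end{lemma}

\begin{proof}
Since $\varrho\one_U$ is Lipschitz and $S_+$ is far from $\Omega$, we have $|v(x)-v(y)|\leq C\min\{1,|x-y|^s\}$ for $x\in\Omega$ and $y\in\R^d$. For $x\in\Omega\setminus\partial U$, we also have $|D^jv|\leq C\delta(x)^{s-j}$ on $B_{\delta(x)/2}(x)$ for $j=1,2$. Splitting the integrals at $|x-y|=\delta(x)/2$ gives
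\begin{gather}
\int k(x,y)|v(y)-v(x)|^2\dd y\leq C(1+|\log\delta(x)|)\leq C\delta(x)^{-s},\notag\\
\sup_{\eta>0}\bigg|\int_{|y-x|>\eta}k(x,y)[v(y)-v(x)]\dd y\bigg|\leq C\delta(x)^{-s}.\label{e:truncated}
\end{gather}
As $\delta^{-s}\in L^1(\Omega)$, the energy is finite. The principal value $f=\mathcal L_kv$ exists on $\Omega\setminus\partial U$, and for some constant $A$ we have $|f|\leq A\ell_Q^{-s}$ on $Q\cap\Omega$ for all $Q\in\W$.

For $Q\in\W_+$, $x\in Q$, and $y\in\widehat Q$, we have $v(y)-v(x)\geq v(x)\geq c\,\ell_Q^s$. For such pairs set
\[
K_1(x,y)=K_1(y,x)=\frac{m(Q)}{|Q||\widehat Q|\,[v(y)-v(x)]},
\]
and set $K_1=0$ elsewhere. Lemma \ref{l:flow} and \eqref{e:parent} give $0\leq K_1\leq Ck$. For $x\in Q\in\W_+$,
\[
\int K_1(x,y)[v(y)-v(x)]\dd y=\frac1{|Q|}\Big(m(Q)-\sum_{\widehat R=Q}m(R)\Big)=\ell_Q^{-s}.
\]
Next, for $x\in Q\cap\Omega$ with $Q\in\W_+$, and $y\in Z_0$, set
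\[
K_2(x,y)=K_2(y,x)=\frac{f(x)+A\ell_Q^{-s}}{v(x)\int_{Z_0}k(x,y')\dd y'}\,k(x,y),
\]
and set $K_2=0$ elsewhere. By \eqref{e:killing}, $0\leq K_2\leq Ck$. For such $x$,
\[
\int K_2(x,y)[v(y)-v(x)]\dd y=-f(x)-A\ell_Q^{-s}.
\]
Hence $K_*=k+AK_1+K_2$ satisfies $\mathcal L_{K_*}v=0$ in $U\cap\Omega$.

For $i=1,2$ and $x\in\Omega\setminus\partial U$, we have $\int K_i(x,y)|v(y)-v(x)|\dd y\leq C\delta(x)^{-s}$. For $K_1$ this follows from Lemma \ref{l:flow}, and for $K_2$ from the fact that $|x-y|\geq\delta(x)$ wherever $K_2(x,y)\neq0$. The term containing $\Theta$ only involves pairs with $v(x)=v(y)=0$. Thus \eqref{e:truncated} holds with $K$ in place of $k$, with a constant independent of $\Theta$. Restricting to $|x-y|>\eta$, using symmetry, and letting $\eta\downarrow0$ by dominated convergence, we obtain $\E(v,\phi)=-2\int_\Omega\phi\,\mathcal L_{K_*}v$. The lemma follows.
\end{proof}

Second, the numbers $m(Q)$ give a Hardy inequality on the zero set. For related inequalities proved with Whitney cubes, see \cite{DV}.

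\begin{lemma}\label{l:hardy}
Let $\phi\in H^s_0(\Omega)$ be nonnegative on $Z_0$, and let $F=\{\phi>0\}\cap Z_0$. Then
\[
\int_{Z_0\cap\Omega}\phi\,\delta^{-s}\dd x\leq C[\phi]_{Z_0}|F|^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\phi_Q$ be the mean of $\phi$ on $Q$. Every chain ends at a cube that does not meet $\Omega$, so $\phi_R=\sum_{Q\succeq R}(\phi_Q-\phi_{\widehat Q})$. Exchanging the sums,
\[
\int_{Z_0\cap\Omega}\phi\,\delta^{-s}\leq\sum_{R\in\W_0}|R|\ell_R^{-s}\phi_R\leq\sum_{Q\in\W_0}m(Q)|\phi_Q-\phi_{\widehat Q}|.
\]
On $Q\times\widehat Q$, the difference $\phi(x)-\phi(y)$ vanishes unless $x\in F$ or $y\in F$. By Lemma \ref{l:flow}, \eqref{e:parent}, and the Cauchy--Schwarz inequality,
\[
\begin{split}
m(Q)|\phi_Q-\phi_{\widehat Q}|&\leq C\ell_Q^{-d-s}\iint_{Q\times\widehat Q}|\phi(x)-\phi(y)|\\
&\leq C\Big(\iint_{Q\times\widehat Q}k(x,y)|\phi(x)-\phi(y)|^2\Big)^{1/2}|F\cap(Q\cup\widehat Q)|^{1/2}.
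\end{split}
\]
The sets $Q\times\widehat Q\subset Z_0\times Z_0$ are disjoint, and the sets $Q\cup\widehat Q$ have bounded overlap. Summing over $Q$ with Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:converse}]
Let $K$ be as in Lemma \ref{l:kernel} and let $u=Mv$, with $M$ and $\Theta$ to be chosen. Truncating a competitor to the range $[0,\sup u]$ strictly lowers $\mathcal J_K$ unless it leaves the competitor unchanged. It therefore suffices to consider $u+\phi\geq0$ with $\phi\in H^s_0(\Omega)$ bounded. Then $\phi\geq0$ on $Z_0$. With $F=\{\phi>0\}\cap Z_0$ and $G=\{\phi=-u\}\cap U\cap\Omega$,
\[
\mathcal J_K(u+\phi)-\mathcal J_K(u)\geq[\phi]^2+\Theta[\phi]_{Z_0}^2+2M\E(v,\phi)+|F|-|G|.
\]
For $x\in G$ and $y\in Z_0$, we have $\phi(y)-\phi(x)\geq Mv(x)$. By \eqref{e:killing}, $[\phi]^2\geq cM^2|G|$. Fix $M$ with $cM^2\geq2$. Lemmas \ref{l:kernel} and \ref{l:hardy} give
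\[
2M|\E(v,\phi)|\leq CM[\phi]_{Z_0}|F|^{1/2}\leq C^2M^2[\phi]^2_{Z_0}+|F|,
\]
with $C$ independent of $\Theta$. Taking $\Theta=C^2M^2$, we conclude that
\[
\mathcal J_K(u+\phi)-\mathcal J_K(u)\geq\tfrac12[\phi]^2.
\]
Thus $u$ is the unique minimizer with its own exterior data.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dimension}]
Theorem \ref{t:geometry}(iii) gives $\dim_{\mathcal H}\Gamma\leq d-s-\eps$. Every segment joining the two balls in (ii) meets $\Gamma$. Projecting along the line through their centers, we get
\begin{equation}\label{e:lowerH}
\mathcal H^{d-1}(\Gamma\cap B_r(z))\geq cr^{d-1}\qquad\text{if }z\in\Gamma\text{ and }B_{4r}(z)\subset\Omega.
\end{equation}
So the dimension lies in $[d-1,d-s)$. The value $d-1$ is attained by taking for $U$ a ball compactly contained in $\Omega$.

Given $\xi\in(0,1-s)$, let $\mathcal C\subset[0,1]$ be the symmetric Cantor set with contraction ratio $2^{-1/\xi}$, and let $U_1$ be the union of its gaps of even generation. Then $\partial U_1=\mathcal C$. An interval of radius $r\leq1$ centered on $\mathcal C$ contains gaps of both parities of length at least $cr$. It meets the $t$-neighborhood of $\mathcal C$ in measure at most $C(t/r)^{1-\xi}r$, and $1-\xi>s$. Hence Theorem \ref{t:converse} applies to
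\[
U=U_1\times(-2,2)^{d-1},\qquad \Omega=(-1,2)\times(-1,1)^{d-1}.
\]
The free boundary is $\mathcal C\times(-1,1)^{d-1}$, which has dimension $d-1+\xi$.
\end{proof}

\section{Perimeter estimates}\label{s:perimeter}

From now on, kernels satisfy \eqref{e:diagonal}, and constants may also depend on $\sigma$. For a one-phase minimizer, let $\chi=\one_P$ and
\[
D_h=\{x:\chi(x)\neq\chi(x+h)\},\qquad F_h=\{x:\chi(x)=\chi(x+2h)\neq\chi(x+h)\}.
\]
We only use these sets well inside $\Omega$, where $F_h\subset D_h\subset\{\delta\leq|h|\}$. Our first lemma compares a minimizer with its translate.

\begin{lemma}\label{l:exchange}
Let $u$ be a one-phase minimizer in $B_{20}$ with $0\in\Gamma$. Let $|h|\leq1$, and suppose that $K'(x,y)=K(x+h,y+h)$ satisfies $|K'-K|\leq\omega k$. Set
\[
w=u(\cdot+h)-u,\qquad Y=\|w\|_{L^2(B_4)}+T(w;0,1)+\omega^{1/2}.
\]
Then, for every integer $n\geq1$,
\begin{align}
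[w]^2_{B_2}&\leq C\big(|D_h\cap B_3|+Y^2\big),\label{e:diffcacc}\\
\iint_{B_2\times B_2}k(x,y)w_+(x)w_-(y)&\leq C\big(n^{-1}|D_h\cap B_3|+n^2Y^2\big).\label{e:interaction}
\end{align}
\end{lemma}

\begin{proof}
The function $u'=u(\cdot+h)$ is a minimizer for $K'$ in $B_{20}(-h)$, and $-h$ lies on its free boundary. Let $\E'$ be the form of $K'$. Lemmas \ref{l:upper} and \ref{l:energy}, applied to $u$ and $u'$, give $\|w\|_{L^\infty(B_4)}+[w]_{B_4}\leq C$.

Let $\psi:\R^d\to[0,\pi/2]$ vanish outside $B_3$, with $\Lip(\psi)\leq2n$. Let $f$ be either $w$ or $w_+$, and set $\phi=f\sin^2\psi$, so that $[\phi]\leq Cn$. We use $u+\phi$ as a competitor for $u$, and $u'-\phi$ as a competitor for $u'$. At each point, the two new values are convex combinations of the two old ones. Where $\psi\in\{0,\pi/2\}$, the old values are either kept or exchanged. Thus the number of positive values among the two can only change on $D_h\cap\{0<\psi<\pi/2\}$, where it grows by at most one. Adding the two inequalities \eqref{e:min} gives
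\[
0\leq2\E(u,\phi)+\E(\phi,\phi)-2\E'(u',\phi)+\E'(\phi,\phi)+|D_h\cap\{0<\psi<\pi/2\}|.
\]
By Lemma \ref{l:energy} for $u'$ on $B_5(-h)$, replacing $\E'$ by $\E$ costs at most $C\omega([\phi]+[\phi]^2)$. Therefore
\begin{equation}\label{e:exchange}
2\E(w-\phi,\phi)\leq|D_h\cap\{0<\psi<\pi/2\}|+Cn^2\omega.
\end{equation}
Let $g=f\sin\psi\cos\psi$. Expanding the integrands gives the identity
\[
\E(f\cos^2\psi,f\sin^2\psi)=\E(g,g)-\iint K(x,y)f(x)f(y)\sin^2(\psi(x)-\psi(y)).
\]
By \eqref{e:cutoff}, it follows that
\begin{equation}\label{e:trig}
\E(f-\phi,\phi)\geq\E(g,g)-Cn^2Y^2.
\end{equation}

Take $f=w$, $n=1$, and $\psi=\pi/4$ on $B_2$. Then $g=w/2$ on $B_2$, and \eqref{e:exchange} and \eqref{e:trig} give \eqref{e:diffcacc}.

Next, split $B_3\setminus B_2$ into $n$ annuli of width $1/n$. One of them meets $D_h$ in measure at most $|D_h\cap B_3|/n$. Let $\psi$ decrease from $\pi/2$ to $0$ across this annulus, and take $f=w_+$. Since $w_-\phi=0$,
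\[
\E(w-\phi,\phi)=\E(f-\phi,\phi)+2\iint K(x,y)\phi(x)w_-(y).
\]
As $\phi\geq0$ everywhere and $\phi=w_+$ on $B_2$, \eqref{e:exchange} and \eqref{e:trig} give \eqref{e:interaction}.
\end{proof}

Call a one-phase minimizer \emph{normalized} if $\Omega=B_{100}$ and $0\in\Gamma$. For $\kappa\in[s,1]$, let $(H_\kappa)$ be the following statement: there is a constant $C$ such that every normalized minimizer, for every kernel with the given $\lambda,\Lambda,\sigma$, satisfies $|\{\delta<t\}\cap B_1|\leq Ct^\kappa$ for all $t>0$. Theorem \ref{t:geometry} gives $(H_s)$.

If $(H_\kappa)$ holds, then every one-phase minimizer satisfies
\begin{equation}\label{e:Hk}
|\{\delta<t\}\cap B_r(z)|\leq C(t/r)^\kappa r^d\qquad\text{if }z\in\Gamma,\ B_{4r}(z)\subset\Omega,\ r\leq10.
\end{equation}
This is trivial for $t>r/100$. Otherwise, cover $\Gamma\cap B_{2r}(z)$ by a bounded number of balls $B_{r/100}(z_i)$ centered on it, and apply $(H_\kappa)$ to each $u_{z_i,r/50}$.

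The main step is the following gain for alternating triples.

\begin{lemma}\label{l:gain}
There is $\theta=\theta(d,s,\sigma)>0$ with the following property. If $(H_\kappa)$ holds for some $\kappa\in[s,1]$, then every normalized minimizer satisfies
\[
|F_h\cap B_4|\leq C|h|^{\kappa+\theta},\qquad |h|\leq1,
\]
where $C$ also depends on the constant in $(H_\kappa)$.
\end{lemma}

\begin{proof}
We may assume that $t=|h|$ is small and positive. Let $w=u(\cdot+h)-u$, fix $z\in\Gamma\cap B_5$, and set
\[
a=\tfrac12\min\{s,\sigma\},\qquad b=\frac\kappa2+\frac s4\leq\frac34.
\]

\emph{Step 1: the size of $w$.} For dyadic $\ell\in[t,4]$, define
\[
X(\ell)=\ell^{-s}\Big(\fint_{B_\ell(z)}w^2\Big)^{1/2},\qquad G(\ell)=(t/\ell)^b+\ell^a.
\]
Lemma \ref{l:upper} gives $X(\ell)\leq C$ and $T(w;z,1)\leq C$. For $\ell\leq1$, we apply Lemma \ref{l:exchange} to $u_{z,\ell}$, with the translation $h/\ell$ of length $\tau=t/\ell$, and with $\omega=\Lambda t^\sigma$. Let $Y(\ell)$ be the corresponding value of $Y$. Splitting the tail into dyadic annuli gives
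\begin{equation}\label{e:Y}
Y(\ell)\leq C\sum_{j\geq0:\ 2^j\ell\leq4}2^{-js}X(2^j\ell)+C\ell^s+Ct^{\sigma/2}.
\end{equation}
We claim that
\begin{equation}\label{e:YG}
Y(\ell)\leq CG(\ell)\qquad\text{for dyadic }\ell\in[t,1].
\end{equation}

Let $\varphi_\eta$ be a standard mollifier at scale $\eta\leq1$. Since $u_{z,\ell}\leq C$ on $B_3$, the gradient of $u_{z,\ell}*\varphi_\eta$ is at most $C/\eta$ on $B_2$. Hence $|w_{z,\ell}*\varphi_\eta|\leq C\tau/\eta$ on $B_1$. Also,
\[
\|w_{z,\ell}-w_{z,\ell}*\varphi_\eta\|_{L^2(B_1)}\leq C\eta^s[w_{z,\ell}]_{B_2}\leq C\eta^s\big(\tau^{\kappa/2}+Y(\ell)\big),
\]
by \eqref{e:diffcacc} and \eqref{e:Hk}. The choice $\eta=\tau^{1/4}$ yields
\begin{equation}\label{e:X}
X(\ell)\leq C\tau^b+C\tau^{s/4}Y(\ell).
\end{equation}
Let $S$ be the maximum of $X/G$ over the finitely many dyadic $\ell\in[t,4]$. We have $G(2^j\ell)\leq2^{js/2}G(\ell)$, and $\ell^s+t^{\sigma/2}\leq2\ell^a$ for $t\leq\ell\leq1$. So \eqref{e:Y} gives $Y(\ell)\leq C(S+1)G(\ell)$. If $\ell\leq1$ and $\tau$ is below a small constant, \eqref{e:X} then gives $X(\ell)/G(\ell)\leq C+S/2$. For all other $\ell$, we have $G(\ell)\geq c$ and $X(\ell)/G(\ell)\leq C$. Hence $S\leq C$, which proves \eqref{e:YG}.

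\emph{Step 2: the interaction at an intermediate scale.} Fix the dyadic $\ell$ with $\ell\leq t^{1/(1+a)}<2\ell$. Then $\tau$ is comparable to $t^{a/(1+a)}$, so $\tau\leq1/4$ for small $t$. Also $\ell^a\leq\tau$, so $G(\ell)\leq2\tau^b$ and $Y(\ell)^2\leq C\tau^{\kappa+s/2}$. In this step and the next, $u$, $w$, $h$, $\delta$, and $F_h$ refer to the rescaled objects, so that $|h|=\tau$. Using \eqref{e:interaction} with $n=\lceil\tau^{-s/6}\rceil$, we find
\[
I:=\iint_{B_2\times B_2}k(x,y)w_+(x)w_-(y)\leq C\tau^{\kappa+s/6}.
\]

\emph{Step 3: alternating triples.} Let $\eta\in(0,1]$. Suppose that $x\in F_h\cap B_1$ and that $\delta\geq\eta\tau$ at each of $x$, $x+h$, $x+2h$. For $y\in B_{\eta\tau/2}(x+h)$, the points $y$ and $y+h$ lie in the same phases as $x+h$ and $x+2h$, respectively. So $w(x)$ and $w(y)$ have opposite signs. By Lemma \ref{l:lower}, both have absolute value at least $c(\eta\tau)^s$. Since $|x-y|\leq2\tau$,
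\[
\int_{B_2}k(x,y)\big[w_+(x)w_-(y)+w_-(x)w_+(y)\big]\dd y\geq c\,\eta^{d+2s}.
\]
The set of such $x$ therefore has measure at most $C\eta^{-d-2s}I$. The rest of $F_h\cap B_1$ has measure at most $3|\{\delta<\eta\tau\}\cap B_2|\leq C\eta^s\tau^\kappa$, by \eqref{e:Hk}. Choosing $\eta^{d+3s}=\tau^{s/6}$, we get
\[
|F_h\cap B_1|\leq C\tau^{\kappa+\theta_1},\qquad \theta_1=\frac{s^2}{6(d+3s)}.
\]

\emph{Step 4: covering.} In the original variables, we have shown that $|F_h\cap B_\ell(z)|\leq C\ell^d\tau^{\kappa+\theta_1}$ for every $z\in\Gamma\cap B_5$. By \eqref{e:Hk}, a maximal $\ell/2$-separated subset of $\Gamma\cap B_5$ has at most $C\ell^{\kappa-d}$ points. The balls of radius $\ell$ about them cover $F_h\cap B_4$. Thus
\[
|F_h\cap B_4|\leq C\ell^\kappa\tau^{\kappa+\theta_1}=Ct^\kappa\tau^{\theta_1},
\]
and the lemma holds with $\theta=a\theta_1/(1+a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perimeter}\textup{(a)}]
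We show that $(H_\kappa)$ implies $(H_{\kappa'})$ for $\kappa'=\min\{\kappa+\theta/2,1\}$. Let $u$ be normalized. Since $\chi$ takes only two values,
\[
\one_{D_h}(x)+\one_{D_h}(x+h)=\one_{D_{2h}}(x)+2\cdot\one_{F_h}(x).
\]
Fix a unit vector $e$ and let $A(t)=t^{-1}|D_{te}\cap B_{1+t}|$. For $t\leq1$, integrate the identity over $B_{1+2t}$ with $h=te$. Each term on the left contributes at least $tA(t)$. By Lemma \ref{l:gain},
\[
A(t)\leq A(2t)+t^{-1}|F_{te}\cap B_3|\leq A(2t)+Ct^{\theta/2}t^{\kappa'-1}.
\]
Iterate until $2^jt\in(1,2]$, where $A\leq C$. Since $\kappa'\leq1$, the sum of the errors is at most $Ct^{\kappa'-1}$. We obtain
\begin{equation}\label{e:Dh}
|D_h\cap B_1|\leq C|h|^{\kappa'},\qquad |h|\leq1.
\end{equation}
If $x\in B_1$ and $\delta(x)<t\leq1/2$, then $B_{2t}(x)$ contains a ball of radius $ct$ in each phase, by Theorem \ref{t:geometry}(ii). By Fubini's theorem,
\[
ct^d|\{\delta<t\}\cap B_1|\leq\int_{B_{2t}}|D_h\cap B_1|\dd h\leq Ct^{d+\kappa'}.
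\]
This proves $(H_{\kappa'})$. Since $\theta$ does not depend on $\kappa$, we reach $(H_1)$ from $(H_s)$ in a number of steps depending only on $d$, $s$, and $\sigma$.

Now \eqref{e:Hk} with $\kappa=1$ is the first estimate in (a). It implies that $\Gamma\cap B_r(z)$ can be covered by $C(r/t)^{d-1}$ balls of radius $t$, which gives the upper bound on $\mathcal H^{d-1}$. The lower bound is \eqref{e:lowerH}. By \eqref{e:Dh} with $\kappa'=1$ and scaling, $\chi\in BV_{\rm loc}(\Omega)$. By Theorem \ref{t:geometry}(ii), $\Gamma$ is the essential boundary of $P$ in $\Omega$, so it is rectifiable by the theorems of De Giorgi and Federer.
\end{proof}

\section{Flatness of the free boundary}\label{s:flat}

Now that $(H_1)$ is known, Lemma \ref{l:gain} gives
\begin{equation}\label{e:Fh}
|F_h\cap B_4|\leq C|h|^{1+\theta},\qquad |h|\leq1,
\end{equation}
for every normalized minimizer. We deduce from this that the free boundary is flat in most small balls. Say that $\Gamma$ is \emph{$\eta$-flat in $B_r(z)$} if, for some unit vector $\nu$,
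\[
\{(x-z)\cdot\nu>\eta r\}\cap B_r(z)\subset P\cap B_r(z)\subset\{(x-z)\cdot\nu\geq-\eta r\}.
\]
Without alternating triples, both phases are almost convex. The next lemma makes this precise by an argument of Hyers--Ulam type \cite{HU}.

\begin{lemma}\label{l:flat}
There is a universal $C_1$ with the following property. If $u$ is normalized and $\Gamma$ is not $C_1\eta$-flat in $B_1$, then there are $h$ and $x\in F_h$ such that $x$, $x+h$, and $x+2h$ all lie in $B_3\cap\{\delta\geq\eta\}$.
\end{lemma}

\begin{proof}
Suppose there is no such triple. We may assume that $\eta$ is small, since $1$-flatness is automatic. Let $f=\dist(\cdot,P)$, and note that $f<1$ on $B_1$. By Theorem \ref{t:geometry}(ii), for each $x\in B_1$ there is $x^*\in P\cap B_3$ with $\delta(x^*)\geq\eta$ and $|x-x^*|\leq f(x)+C\eta$. By assumption, the midpoint of $x^*$ and $y^*$ lies in $P\cup\{\delta<\eta\}$. Therefore
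\[
f\Big(\frac{x+y}2\Big)\leq\frac{f(x)+f(y)}2+C\eta,\qquad x,y\in B_1.
\]
A maximum point of $f$ on a segment $[x,y]\subset B_1$ is the midpoint of an endpoint and another point of the segment. Hence $f\leq\max\{f(x),f(y)\}+2C\eta$ on $[x,y]$. By Carath\'eodory's theorem, $f\leq2dC\eta$ on the convex hull of $P\cap B_1$.

By Theorem \ref{t:geometry}(ii) at the origin, some point at distance at most $C'\eta$ from $0$ has $f>2dC\eta$. Separating it from the convex hull, we find a unit vector $\nu$ with
\[
P\cap B_1\subset\{x\cdot\nu\geq-C'\eta\}.
\]
The same argument for $Z$ gives a unit vector $\nu'$ with $Z\cap B_1\subset\{x\cdot\nu'\leq C'\eta\}$. If $\nu\neq\nu'$, the point $x=(\nu'-\nu)/(2|\nu'-\nu|)$ satisfies $x\cdot\nu'=-x\cdot\nu=|\nu-\nu'|/4$. It lies in one of the phases, so $|\nu-\nu'|\leq4C'\eta$. Thus $\Gamma$ is $5C'\eta$-flat in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perimeter}\textup{(b)}]
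By scaling and a countable covering, it suffices to treat $\Gamma\cap B_1$ for a normalized minimizer. Let $\gamma=\theta/(4d)$. For $r=2^{-j}\leq1/4$ and $\eta=r^\gamma$, let $\Sigma_j$ be the set of $z\in\Gamma\cap B_1$ such that $\Gamma$ is not $C_1\eta$-flat in $B_r(z)$.

If $z\in\Sigma_j$, Lemma \ref{l:flat} gives an alternating triple $x$, $x+h$, $x+2h$ in $B_{3r}(z)\cap\{\delta\geq\eta r\}$. It still alternates if $x$ and $h$ are each moved by less than $\eta r/3$. Hence
\[
\int_{B_{4r}}|F_h\cap B_{4r}(z)|\dd h\geq c(\eta r)^{2d}.
\]
Comparing with \eqref{e:Fh}, we see that an $8r$-separated subset of $\Sigma_j$ has at most
\[
C(\eta r)^{-2d}r^{d+1+\theta}=Cr^{-(d-1-\theta/2)}
\]
points. So $\Sigma_j$ is covered by that many balls of radius $8r$. It follows that $\Sigma=\limsup_j\Sigma_j$ has Hausdorff dimension at most $d-1-\theta/2\leq d-1-\gamma$. If $d=1$, then $\Sigma_j$ is empty for large $j$.

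If $z\in(\Gamma\cap B_1)\setminus\Sigma$, then for all large $j$, $\Gamma$ is $C_12^{-j\gamma}$-flat in $B_{2^{-j}}(z)$, with some normal $\nu_j$. Comparing consecutive scales as at the end of the proof of Lemma \ref{l:flat} gives $|\nu_j-\nu_{j+1}|\leq C2^{-j\gamma}$. Thus $\nu_j$ converges to a unit vector $\nu$ with $|\nu_j-\nu|\leq C2^{-j\gamma}$. The inclusions in (b) follow by choosing $j$ with $2^{-j-1}\leq|x-z|<2^{-j}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:stable}]
For these kernels, \cite[Theorem 1.1]{RW2} provides $\eta_0=\eta_0(d,s,K)>0$ with the following property: if $u$ is a one-phase minimizer in $B_2$, $0\in\Gamma$, and $\Gamma$ is $\eta_0$-flat in $B_1$, then $\Gamma$ is $C^{1,\alpha}$ near $0$ for every $\alpha<s/2$. The kernel is invariant under our rescalings. So, for $z\in\Gamma\setminus\Sigma$, this result applies to $u_{z,r}$ when $r$ is small. The set of points near which $\Gamma$ is not $C^{1,\alpha}$ is therefore contained in $\Sigma$, and it is relatively closed by definition.
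\end{proof}

\end{document}
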